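\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\p}{\partial}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\e}{\varepsilon}
\newcommand{\s}[1]{\mathsf{#1}}
\newcommand{\M}{\mathcal{M}}

\title[Blow-up for the 3D defocusing wave equation]{Blow-up for the 3D defocusing wave equation\\ with any supercritical odd power}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the defocusing wave and Klein-Gordon equations with nonlinearity $|u|^{p-1}u$ in three space dimensions have smooth, compactly supported, complex valued data whose solutions break down in finite time, for every odd $p\ge7$. Hence, among odd powers, global regularity holds exactly up to the energy critical one. The singularity is produced by an infinite cascade of resonant interactions between wave packets. The interactions are controlled by thin sheets of large amplitude, which the cascade itself creates from exponentially small parts of the data. The proof is not computer assisted.
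\end{abstract}
\subjclass[2020]{35L71, 35B44, 35B33, 35B34}
\keywords{Nonlinear wave equation, supercritical exponent, blow-up, nonlinear geometric optics}
\maketitle
\tableofcontents

\section{Introduction}
We consider the global regularity problem for the defocusing nonlinear Klein-Gordon equation
\begin{equation}\label{NLKG}
\ddot u-\Delta u+m_0^2u+|u|^{p-1}u=0,\qquad u:\R^{1+3}\to\C,
\end{equation}
where $p$ is an odd integer and $m_0\ge0$, so that the wave equation is included. The conserved energy is
\[
\int_{\R^3}\Big(|\dot u|^2+|\nabla u|^2+m_0^2|u|^2+\frac2{p+1}|u|^{p+1}\Big)dx .
\]
The question is whether its positivity prevents singularities when it no longer controls small scales, that is, when $p>5$. We first recall what is known on each side of this exponent.

\subsection{Subcritical and critical nonlinearities}
Smooth solutions are global for $p<5$ by J\"orgens \cite{Jor}, and for $p=5$ by Struwe \cite{St1} in the radial case and Grillakis \cite{Gr} in general. In two dimensions the role of the critical power is played by exponential nonlinearities. Ibrahim, Majdoub, Masmoudi and Nakanishi \cite{IMMN} proved scattering for these up to the energy threshold given by the Trudinger-Moser inequality. Struwe \cite{St2} later showed that smooth solutions of the exponential wave equation remain global above that threshold.

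\subsection{Supercritical nonlinearities}
Global existence for supercritical powers was posed as a problem by Bourgain \cite{Bo}. When \cite{IMMN} was written, only weak solutions and instability results such as Lebeau's \cite{Le} were available. Tao \cite{Ta1} obtained blow-up in three dimensions for a system with $40$ components and a specially designed potential. For the Schr\"odinger equation, Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS} derived blow-up for certain powers in dimensions $d\ge5$ from imploding solutions of the compressible Euler equations. Buck, Carballeira, G\'omez-Serrano and Shi \cite{BCGS} then reached $(d,p)=(3,27)$.

For the complex wave equation, Shao, Wei and Zhang \cite{SWZ1} proved blow-up for odd $p\ge29$ if $d=4$ and odd $p\ge17$ if $d\ge5$. Buckmaster and Chen \cite{BC} treated $(d,p)=(4,7)$. Real valued blow-up solutions were constructed by Cadiot, Ionescu and Palasek \cite{CIP} for some powers in $d\ge6$, and by Shao, Wei and Zhang \cite{SWZ2} for large odd $p$ in $d\ge4$. None of these results covers \eqref{NLKG}. In fact the radial Euler profiles used for the wave equation do not exist when $d=3$, and neither do nontrivial real self-similar solutions that are smooth up to the light cone; see \cite{SWZ2} and \cite[Proposition 2.2]{Ta1}.

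We settle the three dimensional problem for every odd power.

\begin{thm}\label{Main}
Let $p\ge7$ be odd and $m_0\ge0$. There are $t_0<0$ and $u_0,u_1\in C_c^\infty(\R^3;\C)$ such that \eqref{NLKG} has a smooth solution on the cone $\{t_0\le t<0,\ |x|\le|t|\}$, with data $(u_0,u_1)$ at $t_0$, which satisfies
\[
|t_j|^{2/(p-1)}|u(t_j,x_j)|\to\infty
\]
along a sequence $(t_j,x_j)\to(0,0)$. In particular, the smooth solution on $\R^3$ with these data has a finite lifespan.
\end{thm}

By finite propagation speed one can add dummy variables. Together with the results of Section 1.1 this gives the following.

\begin{cor}
For odd $p\ge3$, all smooth data for \eqref{NLKG} lead to global smooth solutions if and only if $p\le5$. For odd $p\ge7$, finite time blow-up occurs in every dimension $d\ge3$.
\end{cor}

The proof uses both the gauge invariance and the polynomial form of the nonlinearity, so it does not treat real valued solutions or other powers. We make no claim of stability, and we do not exclude an earlier singularity outside the cone.

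The solution is axially symmetric and consists of wave packets. At step $j$, about $\mu^2$ packets of frequency $\la^j$, the \emph{pumps}, meet at distance $\mu^{-j}$ from the origin. Their common cross section is cut into about $\mu^2$ \emph{cells}. In each cell a chain of four-wave resonances turns the pumps into one packet of frequency $\la^{j+1}$, aimed at the next meeting point. Its amplitude grows on the way, because it approaches the axis. When $\mu$ is close to $\la$, a cell needs about $\la^{2-(p-5)/(p-1)}$ pumps, so there are enough of them when $p>5$.

Three devices make this work without an external force. First, the resonances are switched on one at a time by a thin layered packet of large amplitude, which we call a \emph{crystal}. It is created about $\log j$ steps earlier by a six-wave resonance. Second, the shape of each new packet is dictated by a \emph{seed} of size at most $e^{-j^2}$, present in the data and amplified by a parametric instability. Third, the linearized flow amplifies errors by at most $\exp(j^C)$, whereas the usual energy estimate gives only $\exp(e^{cj})$.

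Several ideas come from elsewhere. Resonant rectangles were used to move energy to high frequencies in \cite{CKSTT}, and our expansions belong to multiphase geometric optics \cite{JMR}. Selecting a resonance by a layered medium is the quasi-phase-matching of nonlinear optics \cite{ABDP}. Parametric instability underlies \cite{Le}, and blow-up by a self-replicating mechanism was proposed in \cite{Ta2}. Cascades in which each scale amplifies a tiny component at the next scale appear for fluids in the work of C\'ordoba and Mart\'inez-Zoroa \cite{CM} and in OpenAI's construction for the Euler equations (see \cite{Zh}), and for a cubic Dirac equation in \cite{Dirac}.

Section 2 fixes the notation and gives general lemmas on approximate solutions. Section 3 proves the estimate for the linearized equation. Section 4 describes the positions and wave vectors of all packets. Sections 5 and 6 treat one step of the cascade and the creation of the crystals. Section 7 completes the proof.

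\section{Notation and useful lemmas}
\subsection{Reduction and parameters}
Write $p=2\ell+1$, so $\ell\ge3$, and $F(w)=|w|^{2\ell}w$. We look for $u=r^{-1/2}w(X)$, where $r$ is the distance to an axis and $X=(t,r,z)\in\R^{1+2}$. A dot between space-time vectors is the Minkowski product, $\Box$ is the wave operator of $\R^{1+2}$, and $\p_k$ is the derivative along $k$.

We choose large constants $\la,E_1,E_2,E_3$ in this order, and then consider only large $j$. Put $\mu=\la^{19/20}$. The parameters of \emph{generation} $j$ are
\begin{gather*}
h=(\mu/\la)^j,\quad T=j^2,\quad g=j^{-E_1},\quad D=g^{-7},\quad \de=g^8,\quad \rho=g^9,\\
\sigma=j^4\de,\quad \e=\mu^{-E_2\log j},\quad N=j^{E_3}.
\end{gather*}
In generation $j$ we measure lengths in units of $\mu^{-j}$, and $w$ in units of $A_j$, where $A_j^{2\ell}\mu^{j(\ell-2)}=2g/h$. The equation becomes
\begin{equation}\label{red}
\Box w+\s vw+2gh^{-1}r^{-\ell}F(w)=0,\qquad \s v=m_0^2\mu^{-2j}-(2r)^{-2}.
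\end{equation}
Supercriticality enters through
\begin{equation}\label{super}
(A_{j+1}/A_j)^2\to(\la\mu^{1-\ell})^{1/\ell}\le\la^{-3/10}.
\end{equation}

Constants $C_0,c_0$ are independent of $\la$, while $C,c$ may depend on it. The letters $B$ and $G$ denote powers of $j$ which may increase from line to line. The exponent of $B$ is independent of $E_1,E_2,E_3$, and that of $G$ is independent of $E_3$. A \emph{polynomial} quantity is bounded by a power of $j$ which may depend on all the constants.

\subsection{Gevrey norms}
For a finite list $Y$ of constant vector fields put
\[
|f|_Y=\sum_\alpha|\alpha|!^{-2}\sup|Y^\alpha f|,\qquad [f]_Y=|f|_Y-\sup|f|.
\]
In affine coordinates $(\xi,y)\in\R\times\R^2$ we write $|f|_\rho$ when $Y=\rho\nabla_y$. All cutoffs are of Gevrey class $2$. We use the following facts, where $1/2\le\vartheta<1$.
\begin{itemize}
\item[(G1)] The norm is submultiplicative. It controls $|f|_{Y'}$ if the fields of $Y'$ are combinations of those of $Y$ with small coefficients. If $\Phi$ is holomorphic and bounded by $R$ within distance $1/R$ of the range of $f$, and $[f]_Y\ll1/R$, then $[\Phi(f)]_Y\le CR^2[f]_Y$.
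\item[(G2)] $|Y_if|_{\vartheta Y}\le C(1-\vartheta)^{-2}|f|_Y$.
\item[(G3)] $|f(\cdot+y)-f|_{\vartheta\rho}\le C(|y|/\rho)^{1/4}(1-\vartheta)^{-1/2}|f|_\rho$.
\item[(G4)] Let $\p_\xi f=\beta\cdot\nabla_yf+\mathcal N(f)+f_0$, where $\mathcal N$ is a polynomial in $f,\bar f$ with Gevrey coefficients and $\mathcal N(0)=0$. Let $Y$ contain $\rho\nabla_y$, and $Y'=(Y,\rho'\p_\xi)$. Then $|f|_{Y'}\le2|f|_Y+2\rho'|f_0|_{Y'}$, provided that $\rho'|\beta|/\rho$ and $\rho'$ times the Lipschitz constant of $\mathcal N$ on the corresponding ball are small.
\end{itemize}
For (G3), bound each difference by $2\|\p^\alpha f\|_\infty^{3/4}(|y|\|\nabla\p^\alpha f\|_\infty)^{1/4}$. For (G4), replace one $\p_\xi$ by the equation and induct on the number of $\xi$ derivatives.

A function is \emph{tame} if $|f|_{\p/R}\le R$ for a polynomial $R$, and \emph{negligible} if such a norm is at most $e^{-cN}$. For families of functions we sum the norms.

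\subsection{Approximate solutions}
A \emph{stage} consists of a slab $\xi_0\le\xi\le\xi_1$ and vectors $k_1,\dots,k_d\in\R^{1+2}$, with $d\le C$. For $n\in\Z^d$ put $k_n=\sum n_ik_i$. The \emph{modes} are the $m\in\Z^d$ with $\sum m_i=1$ and $k_m\cdot k_m=0$. We require that they form a finite set $\M$, that the $k_m$ are future directed, and that
\begin{equation}\label{dio}
\begin{gathered}
G^{-1}\le v_m:=\p_{k_m}\xi\le G,\qquad G^{-1}\le|k_m|\le G,\\
|k_n\cdot k_n|\ge G^{-1}|n|^{-C}\quad\text{unless $n$ is a multiple of a mode.}
\end{gathered}
\end{equation}
The coefficients $r^{-\ell}$ and $\s v$ are modified outside the region where the stage is used, so that they are bounded Gevrey functions. For $w=\sum W_ne^{-ik_n\cdot X/h}$, summed over $\sum n_i=1$, equation \eqref{red} follows from
\begin{equation}\label{full}
i\p_{k_n}W_n+\frac{k_n\cdot k_n}{2h}W_n-\frac h2(\Box+\s v)W_n=gr^{-\ell}F(W)_n .
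\end{equation}
Its leading part is the \emph{envelope system} for $a=(a_m)_{m\in\M}$,
\begin{equation}\label{env}
i\p_{k_m}a_m=gr^{-\ell}F(a)_m .
\end{equation}

A mode is \emph{free} if it is a basis element which occurs in no other mode. If the mode labelled $0$ is free, then $F(a)_0$ is a real multiple of $a_0$. Thus $a_0=e^{i\varphi}\tilde a_0$ with $\varphi$ real and $\p_{k_0}\tilde a_0=0$, and the other equations involve only $|a_0|^2$. We may then \emph{factor out the phase}, which means that norms are applied to $e^{-in_0\varphi}W_n$.

Closed sets $(S_m)_{m\in\M}$ are \emph{admissible} if $S_m+\R_+k_m\subset S_m$ and if, for each $X$, the group $\Gamma(X)$ generated by $\{m:X\in S_m\}$ contains no further mode. Picard iteration shows that solutions of \eqref{env} with data in admissible sets stay in them. Intersections of admissible families are admissible. A \emph{charge} is a homomorphism $\pi:\Z^d\to\Z$. We have the following rule.
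\begin{equation}\label{charge}
\parbox{0.85\textwidth}{The modes with $\pi(m)\ne0$ stay in any closed set which contains their data and is invariant under their forward translations.}
\end{equation}

We use norms
\[
\|W\|=\sum_ne^{|n|}\sup_\xi\Theta_n(\xi)^{-1}|W_n|_{Y(\xi)},
\]
where the suprema inside $|W_n|_{Y(\xi)}$ are taken on the slice. The weights satisfy $0<\Theta_n\le1$ and make $F$ bounded. The fields $G^{-1}\nabla_y$ are combinations of the fields $Y(\xi)$ with bounded coefficients.

\begin{lem}\label{lift}
Let $a$ solve \eqref{env}, with support in admissible sets. Assume that $a$, the coefficients, and $\varphi$ if it is factored out, have norms at most $G$ for the fields $2Y$. Assume that the linearization of \eqref{env} at $a$, with zero data, has an inverse of norm at most $G$ on functions with these supports. Then there is a tame $W$, with $W_n=0$ for $|n|>N$, which solves \eqref{full} up to a negligible error. Its modes have the same data as $a$, and $W_n$ vanishes near $X$ unless $n\in\Gamma(X)$. Moreover
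\[
\|W-a\|\le h^{3/4},\qquad \sum_n\|W_n-a_n\|_{C^2}\le h^{2/3},\qquad\sum_{n\notin\M}|W_n|\le Gh .
\]
\end{lem}
\begin{proof}
Let $\|W\|_Z=\sum|\alpha|!^{-2}\|Z^\alpha W\|$ with $Z=(R_0^{-1}\nabla_y,R_1^{-1}\p_\xi)$. For suitable $R_0\ll R_1\le G$ the hypotheses persist in this norm. Indeed, the tangential derivatives of $a$ and $\varphi$ are controlled by the margin $2Y$, and their commutators with the linearized operator are absorbed if $R_0$ is large. The $\xi$ derivatives are then obtained as in (G4).

Write $W=a+V'+V''$, where $V'$ consists of the modes, and discard the equations with $|n|>N$. For $n\notin\M$, divide \eqref{full} by $k_n\cdot k_n/2h$. This expresses $V''$ as $h$ times terms with at most two derivatives and polynomial bounds. For the modes, apply the linearized inverse. Its source terms contain a factor $h$, or a factor $V''$, or are quadratic in $V'$. Iterate the resulting map $N$ times, starting from zero and multiplying $Z$ by $1-1/N$ at each step. By (G2), in the norm $\|V'\|_Z+h^{-1/8}\|V''\|_Z$ each step preserves the ball of radius $h^{3/4}$ and has Lipschitz constant at most $h^{1/9}$. The final error is therefore negligible. So are the discarded terms, because of the factor $e^{|n|}$. Each step preserves the support property.

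Finally, for $n\notin\M$ the equation gives $(k_n\cdot k_n)W_n=2hgr^{-\ell}F(a)_n+O(h^{3/2})$. Since $F(a)_n=0$ for $|n|>C$, the last bound follows.
\end{proof}

The iteration does not depend on the norm, and it is causal. Hence the lemma may be applied to the same $W$ with several norms, each taken over a set which contains its own past.

\begin{lem}\label{glue}
Let two tame families, vanishing for $|n|>CN$, solve \eqref{full} up to negligible errors near a slice on which their modes agree. Then their difference is negligible in a slab of polynomially small thickness.
\end{lem}
\begin{proof}
Split the difference as $V'+V''$ as above. Integrate the equation of $V'$ across a slab of thickness $1/R$, with $R$ a large polynomial, and use (G4). Estimate $V''$ by division. This gives $\sum|V_n|_{(1-1/N)Z}\le\frac12\sum|V_n|_Z+e^{-cN}$, which we iterate $N$ times.
\end{proof}

Thus a packet is passed from one stage to the next by taking its modes on a slice as new data and interpolating with a cutoff. The next lemma continues the seeds to the past.

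\begin{lem}\label{seed}
Consider a tame approximate solution with one mode $k$, of size $O(e^{-T/2})$ in the tame norm, supported near a bounded piece of a tube parallel to $k$. Suppose $r\ge G^{-1}(1+s)$ along the tube at distance $s$ in the past. Then the solution can be continued up to $s=C\mu^j$, with support within $\de+h^{3/4}s$ of the tube. In each $H^n$ the continuation is $O_n(e^{-T/5})$ and its error is $O_n(e^{-cN})$.
\end{lem}
\begin{proof}
Take coordinates $(s,u,y)$ with $\p_k=\p_s$ and $\Box=2\p_s\p_u-\p_y^2$, and take data on $s=0$. Cut off $r^{-2}$ and $r^{-\ell}$ outside a conical neighborhood of the tube. Let $\mathcal P=\chi(D_{u,y}/R)(1+ih\p_u)^{-1}$, with $R$ polynomial, and solve for $s\le0$
\[
i\p_sW=\mathcal P\big(-\tfrac h2\p_y^2W+\tfrac h2\s vW+gr^{-\ell}F(W)\big).
\]
Apart from the cutoffs this is \eqref{full}. The operator $\mathcal P\p_y^2$ is self-adjoint, and the other terms have small integrable coefficients. Hence $\|\exp(|D/R_0|^{1/2})W\|_{H^2}\le e^{-T/4}$ for a polynomial $R_0$. The frequency cutoff is harmless if $R\gg R_0N^2$.

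Let $b(s)=C/R+hRj|s|$, and let $\Psi=\exp((1+\operatorname{dist}/b)^{1/2})$, where $\operatorname{dist}$ is the distance to the tube. By Schur's test, $\Psi\mathcal P\Psi^{-1}$ is bounded on $L^2$, and $[\Psi,h\mathcal P\p_y^2]\Psi^{-1}$ has norm at most $ChR/b$, whose integral is bounded. So $\|\Psi W\|_2\le1$. We cut off at distance $N^2b$, which is within the stated support if $R$ is large, and interpolate the two bounds. Lemma \ref{glue} joins the result to the given solution.
\end{proof}

\section{Local estimate for the linearized equation}
The linearized potential in \eqref{red} has size about $1/h$, so the usual energy estimate loses $\exp(h^{-1/2})$. This can be avoided where one amplitude is not small, and also at the edge of a single packet.

\begin{lem}\label{lin}
Let $U=\sum_{m\in\M}a_me^{-ik_m\cdot X/h}$ on a ball of radius $1/G$, with \eqref{dio} and $\|a_m\|_{C^2}\le G$. Suppose that for some mode, labelled $1$, and some constant $\eta\ge h^{1/2}$,
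\begin{equation}\label{hyp}
\begin{gathered}
|\p_{k_1}a_1|\le G(|a_1|+\eta),\qquad |a_m|+|\p a_m|\le G\eta\quad(m\ne1),\\
\textstyle\sum|a_m|^2\ge\eta^2\quad\text{unless }\eta=h^{1/2}.
\end{gathered}
\end{equation}
Let $\mathcal R$ be a real-linear potential bounded by $G$. Then, on a concentric ball of radius $G^{-C}$, the flow of $\Box w+h^{-1}F'(U)w+\mathcal Rw=0$ increases the $H^1\times L^2$ norm by at most $h^{-C}$, in either time direction.
\end{lem}
\begin{proof}
Compose the $a_m$ with a smooth retraction which acts coordinatewise, $k_1$ being a coordinate axis. We may thus assume the hypotheses everywhere. Put $M=h^{-1/2}$ and expand
\[
h^{-1}F'(U)w=(V-1)w+\sum_{q\ne0}\nu_qe_qw^\pm,\qquad e_q=e^{-iq\cdot X/h},
\]
where $w^\pm$ is $w$ or $\bar w$, and $V-1$ is the mean of $(\ell+1)h^{-1}|U|^{2\ell}$ over the phases. Each $q$ either equals some $2k_m$ or satisfies $|q\cdot q|\ge1/G$. With $\alpha^2=\eta^2+\sum|a_m|^2$ we have $V\sim1+M^2\alpha^{2\ell}$ and
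\begin{gather*}
|\p^iV|+|\p^i\nu_q|\le GM^2\alpha^{2\ell-i}\ \ (i=1,2),\qquad|\p_{k_1}V|+|\p_{k_1}\nu_q|\le GV,\\
|\nu_q|\le CV,\qquad|\nu_{2k_1}|\le\tfrac\ell{\ell+1}V,\qquad|\nu_q|\le G\eta M\sqrt V\ \ (q\ne2k_1).
\end{gather*}
In this proof $\|f\|=\|e^{-\ga t}f\|_{L^2(\R^{1+2})}$, where $\ga$ is a large power of $G$. Let $R$ be the retarded inverse of $\Box+V$.

\emph{Step 1.} We claim
\begin{equation}\label{R}
\|\sqrt VRf\|\le G\ga^{-1}\|f\|,\qquad\|\sqrt VR\p f\|\le GM\ga^{-1}\|f\| .
\end{equation}
The first bound comes from the multiplier $\p_{k_1}$. By duality with the advanced problem, $\|R\sqrt Vf\|\le G\ga^{-1}\|f\|$. The multiplier $\p_t$ and the bound $|\p_tV|\le GM^2$ then give $\|\p R\sqrt Vf\|\le GM\ga^{-1}\|f\|$. The dual of this is the second bound.

\emph{Step 2.} Let $w$ be a retarded solution with source $f$ and finite norm, and put $K=\|\sqrt Vw\|+\|f\|$. Then
\begin{equation}\label{rough}
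\|\Box w\|+\ga\|\p w\|\le GMK,\qquad\ga\|\p_{k_1}w\|\le G\eta MK .
\end{equation}
The first is the free energy estimate. For the second, use the multiplier $\p_{k_1}$ and include the term $q=2k_1$ in the energy. The energy stays positive, and $\p_{k_1}e_{2k_1}=0$.

Let $P$ be a smooth cutoff to space-time frequencies at most $G^{-C}/h$. Fourier multipliers are understood to act after multiplication by $e^{-\ga t}$. Fix $q$, write $\nu=\nu_q$ and $z=P(e_qw^\pm)$, and split
\[
\nu e_qw^\pm=\nu z+(1-P)(\nu e_qw^\pm)+[P,\nu]e_qw^\pm .
\]
The second term has the form $\p f_1$ with $\|f_1\|\le GK/M$, and the third has norm at most $GK$. By \eqref{R} they contribute $GK/\ga$ to $\|\sqrt Vw\|$. If $q$ is not null, then $\|z\|\le Gh^2\|\Box w\|$, and the same holds for $\nu z$.

\emph{Step 3.} Let $q=2k_m$. Put $L=1$ if $m=1$, and $L=1+1/\eta$ otherwise, so that $|\p_qV|+|\p_q\nu|\le GLV$. Use coordinates with $\p_s=\p_q$ and $\Box=2\p_s\p_u-\p_y^2$. Let $\mathcal D=h\Box+2i\p_s=he_q\Box e_q^{-1}$. Since $|k_1\cdot k_m|\ge1/G$ for $m\ne1$, \eqref{rough} gives
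\begin{equation}\label{z}
\ga L\|z\|+\|\mathcal Dz\|\le GK/M .
\end{equation}
The operator $\mathcal K=1-ih\p_u$ has symbol close to $1$ on the spectrum of $z$. With $\Lambda=-\mathcal K^{-1}\p_y^2\ge0$ we have
\[
\Box=\Lambda-i\p_u\mathcal K^{-1}\mathcal D,\qquad 2i\mathcal K\p_s=\mathcal D+h\p_y^2 .
\]
Define $c_\tau=\nu e^{-\tau V}$, $z_\tau=e^{-\tau\Lambda}z$ and $w_1=\int_0^{1/M}c_\tau z_\tau\,d\tau$. Then
\begin{gather*}
(\Box+V)w_1=\nu z-c_{1/M}z_{1/M}+\int_0^{1/M}\big([\Box,c_\tau]z_\tau-ic_\tau\p_u\mathcal K^{-1}\mathcal Dz_\tau\big)d\tau,\\
[\Box,c]z=2\p_uc\,\p_sz+2\p_u(z\p_sc)-2\p_yc\,\p_yz-z\p_y^2c .
\end{gather*}
For $i\le2$ we have $|\p^ic_\tau|\le GM^2(1+\tau M^2)^{-1+i/2\ell}$. Also $|\p_sc_\tau|\le GLM^2(1+\tau M^2)^{-1}$, and
\[
\|\p_yz_\tau\|+\|\p_sz_\tau\|\le G(\tau^{-1/2}\|z\|+\|\mathcal Dz\|).
\]
Integrate in $\tau$, moving $\p_u$ to the left of $c_\tau$. We find $\|w_1\|\le G\|z\|$ and $(\Box+V)w_1=\nu z+\p f_1+f_0$, with
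\[
\|f_1\|+M^{-1}\|f_0\|\le G(\ga L\|z\|+\|\mathcal Dz\|).
\]
The factor $\ga$ accounts for commuting derivatives with the weight. By \eqref{R} and \eqref{z}, $\|\sqrt VR\nu z\|\le GK/\ga$.

We conclude that $\|\sqrt Vw\|\le GK/\ga$, hence $K\le2\|f\|$. This a priori bound persists when $\mathcal R$ and all $\nu_q$ are multiplied by a parameter in $[0,1]$. By the method of continuity, the retarded solution has finite norm and obeys the bound. To obtain the lemma, multiply a homogeneous solution by a time cutoff of width $h$, apply the bound, and use the free energy estimate on a time interval of length $1/\ga$.
\end{proof}

\section{The configuration of wave packets}
A null vector $\pm\omega(1,\theta)$ has \emph{frequency} $\omega>0$ and \emph{direction} $\theta\in S^1$. A \emph{gate} $(\s a,\s b\to\s c,\s d)$ consists of four future null vectors with distinct directions and $\s a+\s b=\s c+\s d$. The first two are its \emph{parents} and the last two its \emph{products}. Given the parents, there is one product in every other direction. Given one vector and the directions of the other three, with parents and products alternating on the circle, the gate is determined.

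\subsection{Nodes and lines}
The half-space $r\le0$ cuts an arc of directions out of the backward light cone. Call its end points $s_0,s_1$. By a choice of Lorentz coordinates $(t,x)$ on $\R^{1+2}$ we can make it any short arc.

Divide the generations into blocks $J_i\le j<J_{i+1}$, where $J_{i+1}=J_i+\lceil E_2\log J_i\rceil$. For $j$ in block $i$, let $Z_j=-\mu^{-j}(1,\omega_j)$ in the original units, where $\omega_j$ is the direction near $s_{i\bmod2}$ with $r(Z_j)=\sigma\mu^{-j}$. The crystals for block $i+1$ will be created at $Z_{J_i}$.

A \emph{chain} is given by a unit vector $e$ and radii $R_j\sim\mu^{-j}$. Let $e_j$ be $e$ rotated by $j\pi/2$. The \emph{nodes} of the chain are
\[
P_j^\pm=-(T_j,\pm R_je_j),\qquad T_j=\sum_{l\ge j}(R_l^2+R_{l+1}^2)^{1/2}.
\]
Each node is joined by null segments to both nodes of the next generation. We call $\pm e_j$ the direction of $P_j^\pm$. We require $Z_{j+1}-P_j^+$ to be null as well. This condition reads
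\[
\mu^{j+1}R_{j+1}=1-\langle e_j,\omega_{j+1}\rangle+O(1/\mu),
\]
and is solved by contraction in $\ell^\infty$. We use three chains, with different vectors $e$.

Rescale generation $j$ and let $j,\mu\to\infty$. There are eight \emph{limit configurations}, according to $j\bmod4$ and $i\bmod2$. In each, the six nodes and $Z$ lie on the light cone. At each node we choose the following model data.
\begin{itemize}
\item Pump vectors $\s k_+=(1,e_{j-1})$ and $\s k_-=\beta(1,-e_{j-1})$, where $\beta>0$ depends on the node.
\item Directions $\theta_1,\dots,\theta_5$ in cyclic order, with the direction of the node between $\theta_2$ and $\theta_3$.
\item For each of $\theta_2,\theta_4$, gates $(\s k_+,\s k_-\to\s x,\s x')$ and $(\s x,\s k_+\to\s b,\s w)$ with $\s b$ in that direction.
\item The gate $(\s k_+,\s k_-\to\s y,\s y')$ with $\s y$ in the direction of the node.
\end{itemize}
The \emph{seed directions} are $\theta_1,\dots,\theta_5$ and those of $\s x$ and $\s y'$. From each node draw the backward null half-lines in the two pump directions, in the seed directions, and in the direction $s_{(i-1)\bmod2}$. From $Z$ draw those in the three directions $e_{j-1}$ and in the direction $s_{(i-1)\bmod2}$.

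We fix all these choices, before $\la$, with the following properties. The model directions at a node are distinct, except where they are equal by definition, and lie outside the arc. Seed directions differ from all node directions, and from each other within a generation and between consecutive generations. Finally, \emph{the half-lines meet only at common end points}.

The first conditions hold for generic choices and a short arc. For the last, note that a null line through a given point meets a given line off that point for at most two directions. This deals with every pair in which one direction is a free parameter. Pump lines of one chain with different end points have different constant $e_j$ coordinates. For lines into nodes of two different chains, let $e_{j-1}\to\omega_j$ in one chain. Its lines tend to generators of the cone, which miss the others, so the analytic incidence condition does not hold identically.

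\subsection{Cells and networks}
To each block we attach a plane $\Pi$. It is spanned by the wave vector $k_0$ of the crystals of that block, whose direction is near one end of the arc, and a null vector near the other end. At a node $P$ let $\xi^0$ be a normalized affine function vanishing on $P+\Pi$ and increasing along the model directions. Put
\[
\xi=\xi^0+\e^{3/4}(t-t_P).
\]
The stage of the node is the slab $|\xi|\le C_0/\mu$. We use coordinates $y$ on $\{\xi=0\}$ centered at $P$, and describe the data of a mode by transporting them to this plane.

The \emph{core} $Q$ is an ellipse in this plane, centered at $P$. It has semi-axis $\de$ along the line which is Minkowski orthogonal to the direction of the node, and semi-axis $C_1\de/\mu$ across it. Let $P'$ be one of the next two nodes, and $Q'$ its core. The backward light cone of $P'$ meets the plane in a curve which stays within $C_0\de/\mu$ of the long axis of $Q$. We choose $\lfloor c_0\mu^2\rfloor$ points on this curve. At each of them, the projection of $2Q'$ along the null ray to $P'$ is a \emph{cell}.

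A cell has length $\sim\de/\mu$ and width $\sim C_1\de/\mu^2$, and it is transversal to the long axis of $Q$. Indeed, transversality fails only if the normal of the next plane lies in the span of the two node directions, whereas that normal is close to a third null direction. So for $C_1$ large and $c_0$ small we can make the cells disjoint, with their $C_0\de/\mu$-neighborhoods inside $Q/4$. If $P=P_j^+$ and $j+1=J_i$, we add one \emph{special cell}, the disc $|y|\le\de/\mu^2$, which is aimed at $Z_{j+1}$.

Each cell produces an \emph{output} $\s o$, directed from its center to its target. For an ordinary cell, $\s o/\la$ is close to the corresponding model pump vector of $P'$, and these outputs are the pumps of $P'$. For the three special cells aimed at $Z$, we choose the frequencies so that, in the next units, their outputs satisfy
\begin{equation}\label{six}
2k_1+k_2=2k_0'+k_3,
\end{equation}
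where $k_0'$ has frequency close to $1$ and the direction of $Z$. It is the wave vector of the new crystals.

The \emph{network} of a cell consists of the following gates.
\begin{itemize}
\item A final gate $(\s a,\s a'\to\s o,\s c)$, with $\s a,\s a',\s c$ near the directions $\theta_2,\theta_4,\theta_5$.
\item A \emph{ladder} $(\s a_{i-1},\s b_i\to\s a_i,\s c_i)$, $1\le i\le L\le C_0\la$, with $\s a_L=\s a$. Here $\s a_0$ and the $\s b_i$ are close to the model vector $\s b$, and the $\s c_i$ are near the direction $\theta_1$. There is a similar ladder for $\s a'$, with $\s c_i'$ near $\theta_3$.
\item For each vector $\s b$ among $\s a_0,\s b_i,\s a_0',\s b_i'$, a number $\lceil\la^{3/4}\rceil$ of \emph{branches}
\[
(\s k_1,\s k_2\to\s x,\s x'),\qquad(\s x,\s k_3\to\s b,\s w),
\]
close to the model, where $\s k_1,\s k_2,\s k_3$ are pumps.
\end{itemize}
To obtain a ladder, take $\s a_0$ and the $\s b_i$ of equal frequency and with extremely close directions. The $\s c_i$ then have tiny frequencies, and $\s a_L\approx(L+1)\s b_1$. We call the final gate and the two ladders the \emph{skeleton}. It is parametrized by $\s o$ and the directions of its other vectors.

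In a branch, put $K=\s k_1+\s k_2$ and $H=\s k_3-\s b$. The null vector $\s x$ is determined by $2\s x\cdot K=K\cdot K$ and $2\s x\cdot H=-H\cdot H$. Solving these equations gives
\begin{equation}\label{root}
\s x=\s x_0+\kappa\sqrt\Delta\,K\times H,\qquad\Delta=-(K\cdot K)(H\cdot H)\big((K+H)\cdot(K+H)\big),
\end{equation}
with rational $\s x_0$ and $\kappa\ne0$. Since $K+H=\s x'+\s w$, we have $\Delta\ne0$ at the model, so the branches exist.

We group the pumps into disjoint triples, and each cell uses each triple at most once. This is possible because
\begin{equation}\label{count}
C_0\la^{7/4}\ll\mu^2=\la^{19/10}.
\end{equation}
Two further pairs of pumps are reserved for two gates $(\s k_1,\s k_2\to\s y,\s y')$, with $\s y$ aimed at the two next nodes. The \emph{escort} $\s y$ travels with the outputs and serves only to ensure \eqref{hyp}.

The \emph{seeds} are all the vectors $\s x$, $\s b$, $\s c_i$, $\s c_i'$, $\s c$, $\s y'$. The basis of the stage consists of the seeds, the pumps, the two incoming escorts and $k_0$. Every vector of the network is an integer combination of these.

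\subsection{Absence of other resonances}
\begin{lem}\label{alg}
Regard the pumps, the incoming escorts, $k_0$, the outputs and the remaining directions as variables. If $k_n\cdot k_n$ vanishes identically, then $n$ is a multiple of one of the vectors listed above. The same holds for the four vectors in \eqref{six} together with one unrelated null vector.
\end{lem}
\begin{proof}
First consider null vectors constrained only by gates which form a forest. For one gate, $\s a\cdot\s b=\s a\cdot\s c+\s b\cdot\s c$, and the last two products are independent. So $n_1\s a+n_2\s b+n_3\s c$ is identically null only if $n_1(n_2+n_3)=n_2(n_1+n_3)=0$, which gives multiples of the four vectors.

Next, let two trees share one vector $\s v$, and write $k_n=y_1+y_2$ accordingly. We may apply the null rotations fixing $\s v$ to one tree alone. The term of second order in the rotation parameter gives $(y_1\cdot\s v)(y_2\cdot\s v)\equiv0$. Build a tree outward from $\s v$, one gate at a time. Each gate adds two basis vectors whose products with $\s v$ vary independently. Hence $y_i\cdot\s v\equiv0$ forces $y_i$ to be a multiple of $\s v$, and we can induct on the number of gates. Different components can be moved by independent Lorentz transformations, so only one of them occurs in $n$. This proves the claim for forests, and in particular for \eqref{six}.

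The branches create cycles, since the cells share the pumps. The last factor of $\Delta$ in \eqref{root} is linear in the frequency of $\s k_1$, with different roots for different $\s b$. So no nonempty product of the $\Delta$'s is a square, and the signs of the square roots can be changed independently in any identity. If $n$ involved the vectors $\s x$ of two branches, we would get $(K\times H)\cdot(K'\times H')\equiv0$. This is false, as one sees by taking $K=K'$ null and $\s k_3=\s k_3'=0$.

If $k_n=n_{\s x}\s x+y$ involves exactly one such vector, we get $\det(K,H,y)\equiv0$. Subtracting multiples of $K$ and $H$, write $y=\alpha\s k_1+y'$ with $y'$ independent of the triple. The term bilinear in $\s k_1,\s k_2$ gives $\alpha=0$, and then $y'\equiv0$. So $n$ belongs to this one branch, which is a tree. If no $\s x$ occurs, then $n$ belongs to the forest formed by the remaining gates.
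\end{proof}

Put $\alpha=v_1^{-1}+v_2^{-1}-v_3^{-1}-v_4^{-1}$ for each nontrivial relation $m_1+m_2=m_3+m_4$ between the modes of a node.

\begin{lem}\label{gen}
The wave vectors and the planes $\Pi$ can be chosen, with aiming errors $O(\de/j)$, so that the following hold for all large $j$.
\begin{enumerate}
\item[(a)] Condition \eqref{dio} holds at every node and at every $Z_{J_i}$.
\item[(b)] At each node, the numbers $|\alpha|$ of different relations are separated from $0$ and from each other by $1/B$. The directions of the seeds are separated by $1/B$.
\item[(c)] Directions of seeds of generations $j$ and $l$, $j<l\le j^{\log j}$, differ by at least $h^{1/4}$.
\end{enumerate}
\end{lem}
\begin{proof}
Choose the directions of outputs, escorts and crystals at random, uniformly within $\de/j$ of their nominal values. Choose the following uniformly in fixed small open sets: the frequencies of the outputs (one common factor in \eqref{six}), the other directions of the skeletons, and the second null direction of each $\Pi$.

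We use the sublevel estimate for analytic functions (cf.\ \cite[Section 3]{KM}): for a compact analytic family of functions, none identically zero, on a connected neighborhood of a compact set, the part of that set where $|f|\le s$ has measure at most $Cs^c$.

The functions $k_n\cdot k_n$ lie in a finite dimensional space. The linear relations among the products $k_i\cdot k_l$ are defined over $\mathbb Q$, so the integer combinations of these products form a lattice in that space. The parameters of a stage have density at most $G$. By Lemma \ref{alg}, $|k_n\cdot k_n|\le s$ has probability at most $Gs^c$, unless $n$ is a multiple of a mode. Summing over $n$, we can make (a) fail with probability $O(j^{-2})$.

For (b), fix the directions of pumps, outputs, escorts and $k_0$, even allowing coincidences. We claim that every other mode generically has a direction shared with no other mode. In the skeleton these directions are parameters. The three directions of a branch range over an open set as the frequencies of its triple vary. For branches of different cells with the same triple, each of them is a nonconstant function of its own $\s b$. The direction of $\s y'$ varies with its own pumps. This proves the claim.

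Each of $\alpha$ and $\alpha\pm\alpha'$ is a sum $\sum c_m/v_m$, where $\sum c_mm=0$ is a nontrivial relation. Pumps, outputs and escorts are linearly independent in the lattice, so one of the other modes occurs. As a rational function of $\Pi$, the sum has a pole where $\Pi$ contains that mode. The tilt $\e^{3/4}$ is too small to matter. The sublevel estimate now gives (b), with an exponent independent of $E_1$, and it gives (c) in the same way. We conclude by the Borel-Cantelli lemma.
\end{proof}

\subsection{Supports}
The seeds of a cell are supported in that cell, and the seeds $\s y'$ in $Q$. The incoming pumps and escorts are supported in $|y|\le C\de$.

\begin{lem}\label{supp}
There are admissible sets at the node with the following properties. Each output stays within $C_0\de/\mu$ of the forward ray from the center of its cell, and each outgoing escort within $C\de$ of its ray. The crystal stays in its tube. The other modes stay in their incoming tubes or within $C\de$ of the convex cone, with vertex $P$, generated by their wave vectors.
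\end{lem}
\begin{proof}
Fix a cell, put the origin at its center, and let $d=C_0\de/\mu$. The tube of $\s c$ meets the $d$-neighborhood of the plane spanned by $\s a',\s c_L'$ only within $C_0d$ of the origin. So for $t<-C_0d$ it is admissible to confine $\s c$ to its tube, confine $\s a',\s c_L'$ to that neighborhood, and have no $\s o$. For later times, $\s o$ and $\s c$ therefore lie within $C_0d$ of the solid forward light cone.

There is a charge with values $1,1,-1$ on $\s a,\s o,\s c_L$ and $0$ on all other modes. There is another with these values on $\s a',\s c,\s c_L'$. The two triples of directions lie in disjoint arcs, and the seeds among them are end points of those arcs. By \eqref{charge}, each triple stays within $C_0d$ of the half-space which cuts out its arc. The two half-spaces meet the solid forward light cone in sets which have only the origin in common. Hence $\s o$ and $\s c$ have disjoint supports outside a ball of radius $C_0d$. They are the only modes in which the basis element $\s c$ occurs. So outside this ball $\s o$ is not generated by other modes, and it stays in a tube.

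For an escort, apply \eqref{charge} in the same way to $\{\s k_1,\s y\}$ and $\{\s k_2,\s y'\}$, starting from a ball of radius $C\de$. Before the incoming tubes reach such a ball, only pumps with pumps, or seeds with seeds of the same model direction, can overlap, apart from free modes. They generate nothing. Outputs and escorts generate nothing among themselves either. This gives the last assertion.
\end{proof}

The node is at distance $O(1/\mu)$ from the light cone, and the generators of the convex cone make an angle at least $c_0$ with the direction of the node. So all modes except the outputs and outgoing escorts leave the backward cone within $C_0/\mu$ of $P$. We call a ball of this size the \emph{hub} of $P$. The hub of $Z_{J_i}$ is the ball of radius $j\de$.

The crystal wave contains a weak \emph{halo} around each hub. This is a function $D^{-\ell-2}\chi e^{-j^2\phi}$, constant along $k_0$ and supported in the tube through the doubled hub. Here $\phi\ge0$, with $\phi=0$ and $\chi=1$ on the hub, and $\phi\ge1$ wherever $\chi\ne1$. We take the slab of a node wide enough that the other packets enter and leave it outside the halo.

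\section{Transfer of energy to the next scale}
We fix a node. Let $I=|a_0|^2$ be the intensity of the crystal, and let $b$ stand for the other modes. Averaging over the phase of the crystal gives
\begin{equation}\label{kerr}
F(a)_m=\sum_{i=0}^\ell\kappa_iI^{\ell-i}(|b|^{2i}b)_m\qquad(m\ne0)
\end{equation}
with constants $\kappa_i>0$. Where $I$ is large, the first term rotates the phases quickly and the second is the main interaction.

\subsection{The design of the crystal}
Order the gates as follows: first the escorts, then the cells one after another, with the special cell last. Within a cell take the branches, then the ladders, then the final gate. To each gate $R$ we shall assign an interval of a variable $\tau\in[0,S]$, in this order, and a function $\Gamma_R$ supported there, with $|\Gamma_R|\le1/2$ and $S\le CT$. Define $I_*(\xi)$ by
\[
I_*=\frac D{1+\operatorname{Re}\sum_R\Gamma_R(\tau)e^{i\Omega\alpha_R\tau}},\qquad
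\frac{d\tau}{d\xi}=\frac{\kappa_1gI_*^\ell}{r(P)^\ell D},\qquad\Omega=\frac{\kappa_0D}{\kappa_1},
\]
with $\tau=0$ at $\xi=0$. Cut it off over a distance $D^{-\ell-1}$ on both sides. Since $\ell\ge3$, the thickness of this layer is
\begin{equation}\label{thin}
\theta\le CTg^{-1}D^{-2}\le B\rho g^4 .
\end{equation}

Keep only $i=0,1$ in \eqref{kerr}, freeze $r$, drop $\nabla_y$, and put $a_m=e^{-i\Omega\tau/v_m}b_m$. We obtain a cubic ordinary differential equation in $\tau$, which we call the \emph{pointwise system}. By Lemma \ref{gen}(b), its nonoscillatory part on the interval of $R=(1,2\to3,4)$ is
\begin{equation}\label{avg}
iv_m\dot b_m=\Big(2\sum_{m'}|b_{m'}|^2-|b_m|^2\Big)b_m+\frac\p{\p\bar b_m}2\operatorname{Re}(\Gamma_Rb_1b_2\bar b_3\bar b_4).
\end{equation}
The \emph{flux} of a mode is $v_m|b_m|^2$. In \eqref{avg} both parents lose, and both products gain, the same flux $J$, while the other fluxes are constant. In our order one product, say $3$, starts from zero. If $J_1,J_2,J_4$ are the other fluxes at the start of the interval, then
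\begin{equation}\label{flux}
|\dot J|\le2|\Gamma_R|(v_1v_2v_3v_4)^{-1/2}\big((J_1-J)(J_2-J)(J_4+J)J\big)^{1/2}.
\end{equation}
For a given solution, we can choose $\arg\Gamma_R$ so that $\Gamma_Rb_1b_2\bar b_3\bar b_4\in i\R_+$. Then $J$ increases with equality in \eqref{flux}.

The \emph{reference solution} of a cell has all pumps equal to $1$, the seeds of that cell equal to $e^{-T}$, the seeds $\s y'$ equal to $g^{2/3}e^{-T}$, and all other data zero. Define the $\Gamma_R$ successively. Their phases are chosen as above for the reference solution, and $|\Gamma_R|=1/2$ except within unit distance of the ends of the interval. The integral of $|\Gamma_R|$ is fixed as follows.
\begin{itemize}
\item An escort gate runs until $\s y$ has amplitude $g^{2/3}$.
\item A gate in a branch or ladder runs until $J=(1-\la^{-2})\min(J_1,J_2)$.
\item A final gate runs until $\s o$ has amplitude $A_{j+1}/A_j$.
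\end{itemize}
Each branch delivers a flux at least $c_0$, so $\s a$ and $\s a'$ receive at least $c_0\la^{3/4}$. By \eqref{super} the output needs only $C_0\la^{7/10}$. Hence the last requirement can be met. In the special cell, the seed $\s c$ and the target amplitude are multiplied by the number $\varrho$ defined, with the parameters of generation $j+1$, by
\begin{equation}\label{varrho}
g\varrho^{2\ell}\sigma^{-\ell}\de=(j+1)^3,\qquad\text{so that}\quad g^4\le\varrho\le g^2 .
\end{equation}

Each seed is amplified in one gate. Its weight is
\[
\Theta(\tau)=\min\Big(1,\ \exp\Big(-T+\int_0^\tau|\Gamma_R|\Big(\frac{J_1J_2}{v_1v_2v_3v_4}\Big)^{1/2}\Big)\Big),
\]
with the reference values of $J_1,J_2$. For the last seed of the special cell we multiply this by $\varrho$. The weights are extended as constants on each side of the layer. Let $\Theta_n$ be the weight of the last seed which occurs in $n$, or $1$ if there is none. Up to a constant, later seeds have smaller weights, so $F$ is bounded in the weighted norm.

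We regard as parameters the data $f$ of the pumps and the ratios $\zeta$ of the seeds to their reference values.

\begin{lem}\label{ode}
The solution of the pointwise system is holomorphic in $(f,\bar f,\zeta,\bar\zeta)$ within distance $1/B$ of the set $|f_m|,|\zeta_m|\le1$. In the variables $b_m/\Theta_m$ it is bounded by $C$, its linearized forward propagator is bounded by $B$, and it differs from the solution of \eqref{avg} by at most $B/D$.
\end{lem}
\begin{proof}
Consider first \eqref{avg} with $|f_m|,|\zeta_m|\le1$. The right side of \eqref{flux} increases with $J_1,J_2,J_4$. Comparing $\sqrt J$ gate by gate, we see that the fluxes entering a gate, and the flux it transfers, are at most their reference values. In particular $|b_m|\le C\Theta_m$.

A gate which amplifies no seed has an interval of bounded length. Consider one which amplifies a seed of weight $\Theta$, and let $b'$ solve the linearized equation. Put
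\begin{gather*}
x_1=\sum_{m\ne3,4}|\operatorname{Re}\bar b_mb_m'|,\qquad x_2=\sum_{m\ne3,4}|b_m'|/\Theta_m,\\
x_3=(v_3|b_3'|^2+v_4|b_4'|^2)^{1/2}/\Theta,\qquad x=T^2x_1+Tx_2+x_3 .
\end{gather*}
The growth of $\Theta$ compensates the linear coupling of $b_3'$ and $b_4'$. Hence
\[
\dot x_1\le C\Theta^2x,\qquad\dot x_2\le C(x_1+\Theta^2x),\qquad\dot x_3\le C(x_1+x_2+\Theta^2x),
\]
and $\dot x\le C(T^{-1}+T^2\Theta^2)x$. So $x$ grows by a bounded factor as long as $\Theta\le T^{-2}$. The rest of the interval has length $O(\log T)$, and Gronwall's inequality loses a power of $T$ there. The number of gates is bounded, so the propagator is at most $B$.

In the pointwise system the oscillatory coefficients have primitives $O(B/D)$. A polynomial change of variables which is $B/D$-close to the identity therefore turns it into an $O(B/D)$ perturbation of \eqref{avg}. All the claims follow by perturbation, treating $b$ and $\bar b$ as independent.
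\end{proof}

We correct errors in the pumps by means of the last seed $\s c$ of each cell. Multiplying it by $e^{-i\psi}$ multiplies the output by $e^{i\psi}$. At the reference solution, the logarithmic derivative of the output flux with respect to its modulus is at least $c$. Indeed, the relative phase is optimal there, so to first order we may use equality in \eqref{flux}, where a change of the seed amounts to a shift of $\int|\Gamma_R|$. The effect of this seed on earlier gates is $O(Be^{-2T})$.

By the inverse function theorem there is an analytic function $\zeta_*(f)$, defined for $|f-1|\le1/B$, with $|\zeta_*(1)|=1$ and the following property. If the last seed has parameter $\zeta_*(f)$ and the other seeds are as in the reference solution, then $e^{-i\Omega S/v_{\s o}}b_{\s o}(S)$, computed from \eqref{avg}, equals the target amplitude.

\subsection{The envelope system at a node}
We make the following assumptions on the incoming waves.
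\begin{itemize}
\item[(H1)] Each pump has data $f_m$ with $\sup|f_m|\le1+g^{1/4}$ and $[f_m]_{4\rho}\le g^{1/4}$. On $Q$ we have $|f_m-1|_{4\rho}\le g^{1/2}$. The escorts have norm at most $g^{1/2}$. All these data are supported in $|y|\le C\de$.
\item[(H2)] The crystal satisfies $|\tilde a_0|_{4\rho}+|\varphi|_{4\rho}\le G$ on the initial slice. On the supports of the other modes, $|I-I_*|_{4\rho}\le D^{-\ell-1}$.
\end{itemize}
For each cell let $0\le\chi\le1$ be a cutoff supported in it, equal to $1$ except in a rim of relative width $j^{-4}$. We give its seeds the parameters $\zeta=\chi$, except that $\zeta=\chi\zeta_*(f)e^{-i\psi}$ for the last one. Here $\psi=0$ for ordinary cells. For the special cell, $\psi$ is a real function with $[\psi]_{4\rho}\le Bg$, chosen in Section 6. The seeds $\s y'$ get a cutoff equal to $1$ on $Q/2$.

\begin{prop}\label{node}
Under (H1) and (H2), the envelope system has a solution to which Lemma \ref{lift} applies, with the phase of the crystal factored out and with a radius at least $\rho/2$. Each output, divided by its target amplitude, equals $\mathcal Se^{i\psi}$ up to an error $Bg$ in $|\cdot|_{\rho/2}$. Here $\mathcal S=\mathcal S(\chi,f)$ equals $1$ where $\chi=1$, vanishes where $\chi=0$, and satisfies
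\[
|\mathcal S|\le1+Bg^{1/2},\qquad[\mathcal S]_{\rho/2}+|\mathcal S-\mathcal S(\chi,1)|\le Bg^{1/2}.
\]
Each outgoing escort has norm at most $Bg^{2/3}$, and modulus at least $g^{2/3}/2$ on $Q/2$.
\end{prop}
\begin{proof}
Describe each mode along its own rays, and remove the phases $e^{-i\Omega\tau/v_m}$. Let $b^0(\xi,y)$ solve the pointwise system with the given data at $y$, and be constant in $\xi$ outside the layer. By Lemma \ref{ode} and (G1), $b^0$ has weighted Gevrey norm at most $C$, and its propagator has norm at most $B$.

The envelope system differs from the pointwise system in two ways. First, there are terms whose Lipschitz constants have integral at most $Bg$:
\begin{itemize}
\item the nonlinearity outside the layer, which is $O(g)$;
\item the terms $i\ge2$ in \eqref{kerr}, which contribute $O(T/D)$;
\item the variation of $r$ on the supports within the layer, which contributes $O(TD\de)$ by Lemma \ref{supp};
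\item the incoming escorts, the edges of the layer, and the error in (H2).
\end{itemize}
Second, within the layer the other modes are evaluated at points shifted by $O(\theta)$.

Let the radius decrease linearly in $\tau$ from $4\rho$ to $2\rho$. By (G3) and \eqref{thin}, the effect of the shifts at $\tau'$, measured with the radius at $\tau>\tau'$, has Lipschitz constant at most $Bg(\tau-\tau')^{-1/2}$. This kernel is integrable. So Duhamel's formula for $b-b^0$ is a contraction on a ball of radius $Bg$.

The same argument, with the radius decreasing from $\rho$ to $\rho/2$, solves the linearized equations for $m\ne0$ once the variation of $I$ is known. That variation is found first, by integrating the source along $k_0$. The variation of $\tilde a_0$ is found last, by another such integration. So the linearized inverse is bounded by $G$. The assertions on the outputs and escorts hold for the solution of \eqref{avg}, by the flux comparison, the choice of $\zeta_*$ and (G1).
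\end{proof}

After the slab, the outputs aimed at one target travel with their escort. They form a new stage, whose modes are all free and whose nonlinearity is $O(g)$. By (G4), Lemma \ref{lift} applies there with the fields $c_0\rho\p$ in all three directions, and the profiles change by a relative error $O(g)$. In the units of the next generation this radius is $c_0\mu\rho\gg\rho$. The aiming errors are much smaller than the width of $Q'$. Since $Bg\ll g^{1/2}$ and $Bg^{1/2}\ll g^{1/4}$, we conclude:
\begin{equation}\label{ind}
\text{(H1) and (H2) in generation $j$ imply (H1) in generation $j+1$.}
\end{equation}
The size of the supports does not accumulate, because the bound for the outputs in Lemma \ref{supp} is independent of the incoming supports. That lemma and the choice of $C_1$ also show that the ordinary outputs stay in the region where their escort has modulus at least $1/G$.

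\section{Creation of the crystals}
Let $j=J_i$, and write $k=k_0'$ for the vector in \eqref{six}. For each node of block $i+1$ we prescribe the real profile
\[
\sqrt{I_*(\xi^0)}\,\chi+\text{halo},
\]
which is constant along $k$. Here $\chi$ cuts off at distance $C\de$ from the line through the node, with $C$ large enough for Lemma \ref{supp}. For the point $Z_{J_{i+1}}$ we prescribe only a halo. Let $\mathcal A$ be the sum of all these profiles, expressed in the units of generation $j$. It is supported in disjoint tubes within $C\e$ of the ray $\R_-k$. By \eqref{super}, its size is smaller than any given power of $g$ if $E_2$ is large.

\begin{prop}\label{birth}
There are a phase $\psi$ for one special cell and a seed of size $O(e^{-T})$ in the mode $k$ with the following property. After the interaction at $Z_j$, the mode $k$ of the envelope system equals $\mathcal A$ times a factor which is within $D^{-\ell-3}$ of a unimodular constant. The resulting waves satisfy (H2) at all nodes of block $i+1$.
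\end{prop}
\begin{proof}
The stage is the time slab $t_Z-c\le t\le t_Z+c\sigma$. Its modes are the pumps $k_1,k_2,k_3$, the mode $k$, and the free halo created at $Z_{J_{i-1}}$, whose phase we factor out.

The pumps generate a sublattice which does not contain $k$, so the mode $k$ stays in its tubes. There is a linear function which is positive on $k$ and negative on the pumps. Hence the pumps are absent beyond a plane which the tubes cross within $C\de$ of $Z$. All resonant generation thus takes place within $C\de$ of $Z$, and the pumps stay in tubes of radius $C\de$.

Without the mode $k$, the moduli of the pumps are transported. Their phases are explicit integrals, of size $O(j^7)$ by \eqref{varrho}. Along the central ray $\R_-k$, the linearized equation for the mode $k$ is
\[
i\dot a=\nu a+\ga\bar a,\qquad\ga=gr^{-\ell}q\,a_1^2a_2\bar a_3 .
\]
Here $\nu$ is real, and $q$ is a homogeneous polynomial of degree $\ell-2$ in the intensities, with positive coefficients. By \eqref{varrho}, $\int|\ga|\sim j^3$.

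The central ray crosses the rays of the second pump one after another. So we can choose $\psi$ for that pump to make the argument of $\ga\exp(2i\int\nu)$ equal to $\pi/2+O(j^{-4})$ wherever the three cutoffs equal $1$. It suffices to compute $\psi$ from the moduli $|\mathcal S(\chi,1)|$ and to smooth it at scale $\de/B$, which gives $[\psi]_{4\rho}\le Bg$. The rims and the errors in Proposition \ref{node} contribute $O(1/j)$ to $\int|\ga|$.

After the phase $\int\nu$ is removed, the equation is thus $\dot a=|\ga|\bar a$, up to coefficients of integral $O(1/j)$. Give the mode $k$, and all $n$ outside the lattice of the other modes, the weight $\Theta(t)=\exp(-\int_t^\infty|\ga|)$. The weighted propagator is bounded, and there is a solution $b(t)=O(\Theta)$ of final modulus $1$. We take the data of $\mathcal Ab$ as the seed.

Fix a generation $l$ in block $i+1$, and let $e$ be the spatial unit vector in the plane $\Pi$ of that block. In the units of generation $l$, we use the fields
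\begin{equation}\label{fields}
C\rho\,\p_e,\qquad\e^{1/2}\nabla_x .
\end{equation}
We take the norms on the half-space $\{k\cdot X\le-c_0\mu^{j-l}\}$, which contains its past. It contains the tubes for generations up to $l$ and no others. So $\mathcal A$ has norm at most $C\sup|\mathcal A|$ there.

In the units of generation $j$ the fields \eqref{fields} have length $O(\rho\e)$. The pumps have Gevrey radius $c\rho$, and the incoming halo has radius $c\,\e^{1/2}$. Hence their seminorms are very small. The linearization at the solution without the mode $k$ is therefore invertible, with norm at most $G$. In fact $\operatorname{Re}\bar a_ma_m'$ is transported for the pumps and the halo, and the equation for $k$ is a perturbation of size $B\e/\rho$ of that on the central ray. Leaving aside the phase of the halo, which affects nothing else, the bound is $B$. For $E_2$ large, the terms nonlinear in the mode $k$ are smaller than any given power of $g$. Contraction gives the envelope solution, also for the doubled fields, and Lemma \ref{lift} applies.

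Along each ray the mode $k$ solves a homogeneous real-linear equation whose coefficients are that close to $\nu,\ga$. This gives the asserted factorization, in the norm defined by \eqref{fields}.

From then on each tube is a stage with a single mode, and we factor out its phase. The amplitude $\tilde a$ is constant along $k$, and $\varphi$ is bounded by $G$. The linearized equation is solved by two integrations along $k$. So Lemma \ref{lift} applies with the fields \eqref{fields}, together with a field of length $C\rho$ along $k$. Since $\e^{3/4}\ll\e^{1/2}$, these fields control the tangential fields $4\rho\nabla_y$ of the node. Within unit distance of the node, $\xi-\xi^0=O(\e^{3/4})$, and the halo changes $I$ by $O(D^{-\ell-3/2})$. This proves (H2).
\end{proof}

\section{Proof of Theorem \ref{Main}}
\subsection{The approximate solution}
We start at a large generation $J_{i_0}$. We prescribe its pumps so that (H1) holds, together with the crystals of the first two blocks and the halo for $Z_{J_{i_0+1}}$. Then \eqref{ind} and Proposition \ref{birth} let us continue indefinitely. The construction is not circular. The crystals depend only on the wave vectors, which were fixed in Lemma \ref{gen}, and the seeds of a stage depend only on the waves entering it.

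Apply Lemma \ref{lift} to every stage, join the stages by Lemma \ref{glue}, and continue each seed to the past by Lemma \ref{seed}. The seeds of a node are disjoint when they enter its slab, by Lemma \ref{gen}(b). Outside the backward cone, cut off each piece within distance $\de$, by a function $\chi e^{-j^2\phi}$ of the same kind as for the halos. We keep only $t_0\le t<0$, with $t_0$ close to $0$.

We check that different pieces have disjoint supports, with one harmless exception. Within a generation they lie in thin neighborhoods of the half-lines of Section 4.1, which meet only at hubs. Packets which leave the same hub for different targets diverge from each other. A piece of a later generation is close to a generator of the cone. A piece of an earlier generation is close to a generator only at its hub, or far in the past in its own direction. By the choice of directions, only two situations remain.
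\begin{itemize}
\item \emph{Directions near $s_0,s_1$.} The tubes created at $Z_{J_i}$ are parallel and disjoint. They have left the cone before the stage of $Z_{J_{i+2}}$ begins, while $Z_{J_{i+1}}$ lies at the other end of the arc. Later crystal seeds stay within an angle $C\de$ of generators whose directions differ from $\omega_{J_i}$ by at least $c\sigma/j\gg j\de$, where $j=J_i$. So they miss the hub of $Z_{J_i}$. They also miss its tubes, since away from its end the distance of such a tube from the cone is comparable to its distance from $\R_-k$.
\item \emph{Seeds of generations $j<l$ with the same model direction.} Up to distance $h^{-1/2}$ they are separated by their distances from the cone. Beyond that they are separated by Lemma \ref{gen}(c), if $l\le j^{\log j}$. For larger $l$ they may overlap, but the later seed has size $O(e^{-l^2/5})$, which is much smaller than $e^{-N}$.
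\end{itemize}

Let $U$ be the sum of all the pieces, as a function on $[t_0,0)\times\R^3$ in the original variables. Let $\mathcal E$ be the sum of their errors, cut off in the same way, and of the interaction terms just described. Then
\[
\ddot U-\Delta U+m_0^2U+F(U)=\mathcal E\qquad\text{for }|x|\le|t|.
\]
Put $L=|\log|t||$. At time $t$ only generations $j\ge cL$ are present, and those with $j\ge CL$ consist of seeds. Since $e^{-j^2/5}$ decays faster than any power of the frequency $\la^j$, both $U$ and $\mathcal E$ are smooth. They are supported in $|x|\le2|t|$, and for every $n$
\begin{equation}\label{err}
\|U(t)\|_{H^n}\le C_n|t|^{-C_n},\qquad\|\mathcal E(t)\|_{H^n}\le C_n\exp(-cL^{E_3}).
\end{equation}

\subsection{Growth of the linearized flow}
Let $|t|\sim\mu^{-j}$, and use the units of generation $j$. By Lemma \ref{lift}, the harmonics which are not modes contribute at most $G$ to the linearized potential. The same is true of $\s v$ on the support of $U$, and of the seeds outside the hubs. We verify \eqref{hyp} for the remaining part on balls of radius $1/G$.

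In a hub, the crystal mode has modulus at least $1/G$, thanks to its halo. Where ordinary outputs travel together, the same holds for their escort. In both cases we take $\eta=1/G$.

Elsewhere there is at most one mode besides a halo, and we label it $1$. Its envelope equation only rotates its phase, which gives the first condition. By Proposition \ref{birth}, the halo is $\chi e^{-j^2\phi}$ times a factor whose modulus is at least $1/G$ and whose derivatives are at most $G$, up to an error $h^{2/3}$. We take for $\eta$ the larger of $h^{1/2}$ and half the minimum modulus of the halo on the ball. The cutoffs outside the cone multiply all the modes by a common factor of the same form, so they preserve \eqref{hyp} with a smaller $\eta$.

Thus Lemma \ref{lin} applies on every ball where the potential exceeds $G$. On the other balls we use the ordinary energy estimate in $\R^3$. By finite propagation speed and a partition of unity, the linearized flow on axially symmetric functions has norm at most $e^{Cj}$ over a time $1/G$. Multiply these bounds over all steps and generations. We find that the flow from time $t$ back to any earlier time has norm at most
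\begin{equation}\label{growth}
\exp(CL^{C_*})\quad\text{on }H^1\times L^2,
\end{equation}
where $C_*\ge1$ is \emph{independent of $E_3$}. Differentiating the equation and using \eqref{err}, we obtain the same bound on $H^{n+1}\times H^n$, with $C$ replaced by $C_n$. (Near the axis the potential is harmless, and away from it we differentiate in $r$ and $z$.)

\subsection{The exact solution}
Choose $E_3>C_*+2$. We solve
\[
\ddot v-\Delta v+m_0^2v+F'(U)v=-\mathcal E-\big(F(U+v)-F(U)-F'(U)v\big)
\]
by Duhamel's formula, backward from $t=0$, in the norm
\[
\sup_{t_0\le t<0}\exp(L^{C_*+1})\,\|(v,\dot v)(t)\|_{H^2\times H^1}.
\]
By \eqref{err} and \eqref{growth}, this is a contraction on the unit ball if $t_0$ is close to $0$. The same estimates in $H^{n+1}\times H^n$, together with uniqueness and persistence of regularity, show that $v$ is smooth. It has compact support by finite propagation speed.

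Hence $u=U+v$ has data in $C_c^\infty(\R^3)$ at $t_0$ and solves \eqref{NLKG} in the cone. At a node of generation $j$, which lies inside the cone at $|t|\sim\mu^{-j}$, the crystal gives
\[
|u|^{p-1}\ge c\,(A_j^2\mu^jD)^\ell=2c\,gD^\ell(\la\mu)^j .
\]
Since $\la>\mu$, we have $t^2|u|^{p-1}\to\infty$ along the nodes. The solution on $\R^3$ with the same data agrees with $u$ in the cone as long as it is smooth, so it cannot remain smooth up to $t=0$. \qed

\end{document}
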